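\documentclass[a4paper,10pt]{article}

\usepackage{geometry}
\usepackage{amsthm,amssymb,amsmath}
\usepackage{enumitem}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{definition}{Definition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{observation}{Observation}[section]

\newcommand{\cA}{\mathcal{A}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}

\title{Routing $k$ pairs with congestion more than $k/2$ in digraphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The directed disjoint paths problem with congestion $c$ asks whether $k$ given pairs of vertices of a digraph can be joined by directed paths so that no vertex is used by more than $c$ of them. Bentert, Cavallaro, Heindl, Kawarabayashi, Kreutzer and Schr\"oder proved that it is NP-complete for $k \ge 3c-1$ and polynomial for $(k,c)=(3,2)$. They left all other cases with $k>c$ open.

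We prove that the problem can be solved in polynomial time on all digraphs, for all fixed $k$ and $c$ with $k<2c$. In particular, this holds for congestion $k-1$ and every $k \ge 3$.

The algorithm rests on a directed analogue of the unique linkage theorem: if $k<2c$, and every vertex of a feasible instance is needed, then the directed tree-width is bounded in terms of $k$. This statement is false whenever $k \ge 2c$.
\end{abstract}

\section{Introduction}

Joining prescribed pairs of vertices by disjoint paths is one of the basic tasks of algorithmic graph theory. In undirected graphs it can be done in polynomial time for any fixed number $k$ of pairs, by a theorem of Robertson and Seymour~\cite{rs13}. In digraphs, Fortune, Hopcroft and Wyllie~\cite{fhw} showed that two pairs already make the problem NP-complete.

A natural response is to let the paths overlap to a limited extent. An \emph{instance} consists of a digraph $D$ and pairs $(s_1,t_1),\ldots,(s_k,t_k)$ of vertices, not necessarily distinct. A \emph{routing with congestion $c$} is a tuple $(P_1,\ldots,P_k)$, where $P_i$ is a directed path from $s_i$ to $t_i$, such that every vertex lies on at most $c$ of the paths. We write $(k,c)$-\textsc{Routing} for the problem of deciding whether one exists. The problem is trivial if $k \le c$. For fixed $k$ and $c \ge 2$ it is polynomial on
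\begin{itemize}
\item acyclic digraphs, where congestion $k-d$ can even be handled in time $n^{O(d)}$~\cite{akmr},
\item digraphs of bounded directed tree-width~\cite{jrst},
\item strongly $k$-connected digraphs~\cite{ccls}, see also~\cite{clns,emw}.
\end{itemize}

General digraphs have proved much harder. Whether congestion restores tractability was asked in~\cite[Problem 9.5.8]{classes}. Giannopoulou, Kawarabayashi, Kreutzer and Kwon~\cite{gkkk} gave a polynomial algorithm that either finds a routing with congestion $2$ or rules out one with congestion $1$, and they conjectured that $(k,2)$-\textsc{Routing} is polynomial for every $k$. Bentert, Cavallaro, Heindl, Kawarabayashi, Kreutzer and Schr\"oder~\cite{bentert} refuted this by proving that $(k,c)$-\textsc{Routing} is NP-complete whenever $k \ge 3c-1$. What remains is the following.

\begin{problem}[cf.~\cite{bentert,ccls}]\label{prob:main}
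For which $k$ and $c$ with $c<k<3c-1$ is $(k,c)$-\textsc{Routing} solvable in polynomial time?
\end{problem}

The second main result of~\cite{bentert} is a polynomial algorithm for $(k,c)=(3,2)$. To our knowledge this is the only case of Problem~\ref{prob:main} settled in the literature. Its proof uncrosses directed separations of order at most two, and as the authors point out, this becomes considerably harder for larger separations.

\paragraph{Our results.}
We solve Problem~\ref{prob:main} whenever a vertex may be shared by a majority of the paths.

\begin{theorem}\label{thm:alg}
For all fixed positive integers $k$ and $c$ with $k<2c$, there is a polynomial-time algorithm that, given an instance with $k$ pairs, finds a routing with congestion $c$ or decides that none exists.
\end{theorem}

Thus congestion $k-d$ is tractable on all digraphs for all fixed $k>2d$. For $d=1$ this gives a complete answer: $(k,k-1)$-\textsc{Routing} is NP-complete for $k=2$ by~\cite{fhw}, and polynomial for every $k \ge 3$. The range $2c \le k \le 3c-2$ of Problem~\ref{prob:main} is not settled here.

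In undirected graphs, the algorithm of~\cite{rs13} depends on the \emph{unique linkage theorem}~\cite{rs21}, which bounds the tree-width of a graph whose only solution uses all of its vertices. We prove a directed theorem of this kind. Given $c$, we call an instance \emph{feasible} if it has a routing with congestion $c$, and a vertex \emph{essential} if all such routings use it.

\begin{theorem}\label{thm:struct}
For all positive integers $k$ and $c$ with $k<2c$ there is an integer $\ell$ with the following property. For every feasible instance with $k$ pairs in a digraph $D$ and every $Z \subseteq V(D)$, there is a set $Y$ of at most $\ell$ vertices such that each strong component of $D-Y$ contains at most half of $Z$ or contains no essential vertex.
\end{theorem}

If all vertices are essential, then every set $Z$ has a balanced separator of size at most $\ell$, and so the directed tree-width of $D$ is bounded~\cite{jrst,reed}. Here the condition $k<2c$ is exactly what is needed.

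\begin{proposition}\label{prop:sharp}
The conclusion of Theorem~\ref{thm:struct} fails for all positive integers $k$ and $c$ with $k \ge 2c$, even for instances in which every vertex is essential.
\end{proposition}

For $(k,c)=(4,2)$, instances containing a large wall of essential vertices were found earlier by Milani, as reported in~\cite{bentert}.

Theorem~\ref{thm:struct} says that a digraph of large directed tree-width has a vertex that can be deleted, but it does not say which one. Our algorithm never identifies such a vertex. It computes the lexicographically least routing by dynamic programming, and Theorem~\ref{thm:struct} enters only in the proof of correctness. The sets on which partial solutions are stored may cross arbitrarily, so no uncrossing is needed. In undirected graphs, Zhao and Xiao~\cite{zhaoxiao} likewise use the unique linkage theorem to analyse an algorithm that keeps cheapest partial solutions.

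\paragraph{Structure of the paper.}
Section~\ref{sec:prelim} fixes notation and states the two results we need from structural digraph theory. Section~\ref{sec:struct} proves Theorem~\ref{thm:struct}, and Section~\ref{sec:alg} derives Theorem~\ref{thm:alg} from it. Section~\ref{sec:sharp} contains the construction for Proposition~\ref{prop:sharp}, and Section~\ref{sec:conc} closes with a conjecture.

\section{Preliminaries}\label{sec:prelim}

\paragraph*{Notation.}
We put $[n]:=\{1,\ldots,n\}$. Paths, walks and cycles are directed, and a path may consist of a single vertex. \emph{Disjoint} means vertex-disjoint. We write $P[x,y]$ for the subpath of $P$ from $x$ to $y$. Paths and strong components are often identified with their vertex sets, and a vertex set is called strongly connected if the subdigraph it induces is. A set $Q$ \emph{separates} $U$ from $U'$ if it meets all paths from $U$ to $U'$. We use the following fact repeatedly.

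\begin{observation}\label{obs:leave}
Let $A$ be a strong component of $D-Y$. A path in $D-Y$ with both ends in $A$ is contained in $A$. Hence every path in $D$ has at most $|Y|+1$ maximal subpaths inside $A$, and at most $|Y|+2$ maximal subpaths outside $A$.
\end{observation}

We will route paths through brambles of congestion two, each of whose members has a marked vertex.

\begin{definition}
A \emph{thin bramble} in $D$ is a family $(B_w)_{w \in W}$ of strongly connected vertex sets, indexed by a set $W \subseteq V(D)$, such that $w \in B_w$ for all $w$, any two members intersect, and every vertex lies in at most two members.

For $Y \subseteq V(D)$ let $W(Y):=\{w \in W : B_w \cap Y=\emptyset\}$. The \emph{core} $C(Y)$ is the strong component of $D-Y$ that contains all $B_w$ with $w \in W(Y)$. If $W(Y)$ is empty, we put $C(Y):=\emptyset$. The \emph{rank} of a set $U \subseteq V(D)$ is
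$$\rho(U):=\min\{|Y| : U \cap C(Y)=\emptyset\}.$$
\end{definition}

The following properties are immediate, and we use them without further reference.

\begin{observation}
We have $W(Y) \subseteq C(Y)$ and $|W(Y)| \ge |W|-2|Y|$. If $Y \subseteq Y'$, then $C(Y') \subseteq C(Y)$. The rank is monotone and subadditive, it is at most $1$ on single vertices, and it never exceeds $|W|$. Consequently, a path of rank $a$ has initial and terminal subpaths of every rank in $[a]$.
\end{observation}

The first result we need is due to Campos, Costa, Lopes and Sau, and strengthens earlier results in~\cite{emw,gkkk}. We state its case of congestion two, without the algorithmic part. For $m=1$ it is trivial.

\begin{theorem}[cf.~\cite{ccls}]\label{thm:crossbar}
Let $D$ be a digraph with a thin bramble of at least $4m^2+2m-2$ members, and let $S=\{s_1,\ldots,s_m\}$ and $T=\{t_1,\ldots,t_m\}$ be disjoint sets of $m$ vertices. Suppose that for every set $Q$ of fewer than $m$ vertices and every member $B$ disjoint from $Q$, the digraph $D-Q$ has a path from $S$ to $B$ and a path from $B$ to $T$. Then the pairs $(s_i,t_i)$ have a routing with congestion $2$.
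\end{theorem}

The second result is the Directed Grid Theorem. A \emph{cylindrical wall of order $p$} consists of disjoint cycles $O_1,\ldots,O_p$ and disjoint paths $R_1,\ldots,R_{2p}$ with ends in $O_1 \cup O_p$, such that each $O_i \cap R_j$ is a path with at least one arc. Each cycle meets $R_1,\ldots,R_{2p}$ in this order. The path $R_j$ meets $O_1,\ldots,O_p$ in this order if $j$ is odd, and in the reverse order if $j$ is even. The ends of the paths $O_i \cap R_j$ are the \emph{nails}. A vertex set $A$ is \emph{well-linked} if for all $A',A'' \subseteq A$ of equal size there are $|A'|$ disjoint paths from $A'$ to $A''$.

\begin{theorem}[{Kawarabayashi and Kreutzer~\cite[Theorem 7.1]{kk}, as stated in~\cite{kkkx}}]\label{thm:wall}
For every $p \ge 2$ there is an integer $f(p)$ with the following property. If $A$ is a well-linked set of size $f(p)$ in $D$, then $D$ contains a cylindrical wall of order $p$ such that, for every set $F$ of $p$ nails, there are $p$ disjoint paths from $F$ to $A$ and $p$ disjoint paths from $A$ to $F$.
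\end{theorem}

We use it through the next lemma. Its proof combines two known ideas: a minimum cover of a bramble is well-linked~\cite{reed}, and a wall contains a bramble of congestion two~\cite{emw}.

\begin{lemma}\label{lem:bramble}
For every $N \ge 1$ there is an integer $q$ such that for every digraph $D$ and every $Z \subseteq V(D)$ one of the following holds.
\begin{enumerate}[label=(\roman*)]
\item For some set $Y$ with $|Y|<q$, no strong component of $D-Y$ contains more than half of $Z$.
\item There is a thin bramble such that $C(Y)$ contains more than half of $Z$ whenever $|Y|<N/2$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $p:=N+1$ and $q:=\max\{p,f(p)\}$. Call a set \emph{big} if it is strongly connected and contains more than half of $Z$. Let $A$ be a smallest set meeting all big sets. If $|A|<q$ then (i) holds, so assume $|A| \ge q$.

For $|Y|<|A|$, the digraph $D-Y$ has a unique big strong component $M(Y)$, and it contains every big set disjoint from $Y$. Hence $Y \cup (A \cap M(Y))$ meets all big sets, and the minimality of $A$ gives
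\begin{equation}\label{eq:cover}
|A \setminus M(Y)| \le |Y|.
\end{equation}
By Menger's theorem, $A$ is well-linked. Apply Theorem~\ref{thm:wall} to a subset of $A$ of size $f(p)$.

For $i \in [N]$, let $E_i$ be the path that leaves $O_i$ along $R_{2i-1}$, follows $O_p$ from $R_{2i-1}$ to $R_{2i}$, and returns to $O_i$ along $R_{2i}$. The paths $E_i$ are disjoint, and $E_i$ meets $O_j$ for all $j \ge i$. So the sets $V(O_i \cup E_i)$, each indexed by a vertex of $O_i$, form a thin bramble with $N$ members.

Let $|Y|<N/2$. Then $C(Y)$ contains some $O_i$, and hence a set $F$ of $p$ nails. Among $p$ disjoint paths from $F$ to $A$, at most $|Y|$ meet $Y$, and by~\eqref{eq:cover} at most $|Y|$ end outside $M(Y)$. Thus $D-Y$ has a path from $C(Y)$ to $M(Y)$. By symmetry it has one in the other direction, so $C(Y)=M(Y)$.
\end{proof}

\section{Separating the Essential Vertices}\label{sec:struct}

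Throughout this section, $k$ and $c$ are fixed with $k \le 2c-1$, and all constants may depend on them. Routings have congestion $c$. We may assume $c \ge 2$, since for $k=1$ the value of $c$ is irrelevant. Unless stated otherwise, cores and ranks refer to a fixed thin bramble $(B_w)_{w \in W}$ in $D$.

Our goal is to show that the essential vertices form a set of bounded rank. We do so by discarding the middle of every path of large rank in a routing, and proving that what is left is enough to guarantee feasibility.

\begin{definition}
A \emph{partial routing} divides $[k]$ into \emph{closed} and \emph{open} indices. For each closed index $i$ it has a path from $s_i$ to $t_i$, called a \emph{closed path}. For each open index $i$ it has a path $F_i$ starting in $s_i$, called a \emph{front}, and a path $T_i$ ending in $t_i$, called a \emph{tail}. Every vertex lies on at most $c$ of all these paths, where $F_i$ and $T_i$ count separately.
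\end{definition}

In Subsection~\ref{sec:link} we connect paths of large rank to the bramble. In Subsection~\ref{sec:complete} we try to close all open indices at once through the bramble, and describe what can go wrong. In Subsection~\ref{sec:close} we show that a failure allows us to close one index by a path of bounded rank.

\subsection{Linking Paths to the Bramble}\label{sec:link}

Put $g(M):=3k^2(3k+M)$. It is important that the bound on $|X|$ in the next lemma does not depend on $b$.

\begin{lemma}\label{lem:stubs}
For all integers $b,M \ge 0$ there is an integer $a$ such that the following holds. Let $|Y| \le b$, and let $F_1,\ldots,F_m$ be paths of rank at least $a$, where $m \le k$. Then there are initial subpaths $S_i$ of $F_i$ and a set $X$ with $|X| \le g(M)$ such that all $S_i$ avoid $C(Y \cup X)$, and the following is true.

For every set $X'$ with $|X'| \le M$, writing $Y':=Y \cup X \cup X'$, there are $3km$ disjoint paths in $D[C(Y)]$, of which $3k$ are assigned to each $S_i$, such that each of them
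\begin{enumerate}[label=(\alph*)]
\item starts on the path $S_i$ it is assigned to, and has no other vertex in $S_1 \cup \cdots \cup S_m$,
\item ends in $W(Y')$, and
\item does not leave $C(Y')$ after entering it.
\end{enumerate}
\end{lemma}

We call the paths $S_i$ \emph{stubs}, and the paths assigned to a stub its \emph{links}.

\begin{proof}
Let $N:=3k(3k+M)$, so that $g(M)=kN$. Replace each $F_i$ by an initial subpath of rank exactly $b+kN+1$. Choose $Y^* \supseteq Y$ of size at most $b^*:=b+k(b+kN+1)$ such that $C(Y^*)$ avoids all $F_i$. We take $a>2(b^*+3kN)$. As $|W| \ge a$,
\begin{equation}\label{eq:nonempty}
W(Y^* \cup Q) \neq \emptyset \quad\text{whenever } |Q| \le 3kN.
\end{equation}
Let $H:=D[C(Y)]$ and $W_0:=W(Y^*)$. The sets $B_w$ with $w \in W_0$ lie in $H$ and avoid all $F_i$.

\emph{Choice of the stubs.} Given initial subpaths $S_1,\ldots,S_m$ with union $U$, an \emph{exit} of $S_i$ is a path in $H$ from $S_i$ to $W_0$ that meets $U$ only in its first vertex. Choose the $S_i$ of minimum total length such that, for each $i$, either $S_i=F_i$ or $S_i$ has $N$ disjoint exits. No $S_i$ has $N+1$ disjoint exits. Otherwise we could delete its last vertex, which destroys at most one of these exits and no exit of another $S_j$. Every path in $H$ from $U$ to $W_0$ contains an exit. So by Menger's theorem some set $Q_0$ of size at most $kN$ separates $U$ from $W_0$ in $H$.

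Call a set $Q$ a \emph{barrier} if $H-Q$ has no path from $U$ to $C(Y \cup Q)$. In particular, $U$ then avoids $C(Y \cup Q)$. Since $C(Y \cup Q)$ is a strongly connected subset of $H-Q$, any set $Q$ that separates $U$ in $H$ from some vertex of $W(Y \cup Q)$ is a barrier. By~\eqref{eq:nonempty} this applies to $Q_0$. Hence $\rho(U) \le b+kN$, so no $S_i$ equals $F_i$, and every $S_i$ has $N$ disjoint exits. Let $X$ be a smallest barrier. Then $|X| \le kN$.

\emph{Choice of the links.} Let $X'$ be given and put $W_1:=W(Y^* \cup X \cup X')$. This is a subset of both $W_0$ and $W(Y')$. The set $X$ separates $U$ from $W_1$ in $H$, and by~\eqref{eq:nonempty} any smaller separating set would be a barrier. So the maximum number of disjoint exits ending in $W_1$ is exactly $|X|$.

We claim that each $S_i$ has $N/3$ disjoint exits ending in $W_1$. Let $|Q|<N/3$. Among $N$ disjoint exits of $S_i$, at most $|Q|$ meet $Q$, and at most $2|Q|$ end in a vertex $w$ such that $B_w$ meets $Q$. Take an exit of neither kind, ending in $w$ say. By~\eqref{eq:nonempty} there is $w' \in W_1$ such that $B_{w'}$ avoids $Q$. The set $B_w \cup B_{w'}$ is strongly connected and avoids $U \cup Q$, so $S_i$ has an exit that ends in $w'$ and avoids $Q$. The claim follows from Menger's theorem in the digraph obtained from $H$ by deleting all arcs with head in $U$.

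In this digraph, the subsets of $U$ that can be linked into $W_1$ by disjoint paths are the independent sets of a matroid~\cite{perfect}. Its bases have size $|X|$, and each $S_i$ contains an independent set of size $k(3k+M)$. We may therefore build an independent set by adding $3k+M$ new elements from each of $S_1,\ldots,S_m$ in turn, and extend it to a basis. This gives $|X|$ disjoint exits ending in $W_1$, with $3k+M$ of them assigned to each $S_i$. All of them meet $X$, so each meets $X$ exactly once. At most $M$ of them meet $X'$, and for each $i$ we keep $3k$ that do not.

The paths we keep satisfy (a) and (b). Up to and including its vertex in $X$, such a path avoids $C(Y \cup X) \supseteq C(Y')$, because $X$ is a barrier. After that vertex it runs in $D-Y'$, and it ends in $C(Y')$. So (c) follows from Observation~\ref{obs:leave}.
\end{proof}

Reversing all arcs changes neither cores nor ranks. The lemma therefore also applies to tails. Their stubs are terminal subpaths, and their links run from $W(Y')$ to the stubs.

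\subsection{Routing Through the Bramble}\label{sec:complete}

A vertex $v$ is \emph{$Y$-shallow} on a front $F_i$ if $v \in F_i$ and $F_i[s_i,v]$ avoids $C(Y)$. It is $Y$-shallow on a tail $T_i$ if $v \in T_i$ and $T_i[v,t_i]$ avoids $C(Y)$.

\begin{lemma}\label{lem:complete}
For every $b \ge 0$ there is an integer $a(b) \ge b$ such that the following holds. Suppose that an infeasible instance has a partial routing whose fronts and tails have rank at least $a(b)$, and whose closed paths avoid $C(Y_0)$, where $|Y_0| \le b$. Then:
\begin{enumerate}[label=(\roman*)]
\item There are a set $Y \supseteq Y_0$ with $|Y| \le a(b)$ and a vertex that is $Y$-shallow on $c$ tails.
\item For every set $J$ of $c$ open indices, there are a set $Y \supseteq Y_0$ with $|Y| \le a(b)$, indices $j,j' \in J$, and a path in $D[C(Y_0) \setminus C(Y)]$ from a $Y$-shallow vertex of $F_j$ to a $Y$-shallow vertex of $T_{j'}$.
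\end{enumerate}
\end{lemma}
\begin{proof}
We prove both parts together, taking $J:=\emptyset$ for (i). Let $I$ be the set of open indices. It is non-empty, since the instance is infeasible. We form three groups of paths, some of which may be empty:
$$\text{(1) the tails } T_i,\ i \in J; \qquad \text{(2) all fronts}; \qquad \text{(3) the tails } T_i,\ i \in I \setminus J.$$
Put $M_3:=0$, $M_2:=g(M_3)$, $M_1:=g(M_2)+g(M_3)$ and $b':=b+g(M_1)+M_1$. Choose $a(b) \ge 2b'+4k^2+2k$ large enough for Lemma~\ref{lem:stubs} with parameters $b'$ and $M_h$, for $h=1,2,3$.

For $h=1,2,3$ in turn, apply Lemma~\ref{lem:stubs} to group $h$, the set $Y_{h-1}$ and the number $M_h$. This gives stubs and a set $X_h$, and we put $Y_h:=Y_{h-1} \cup X_h$. Let $Y:=Y_3$ and $C:=C(Y)$, so that $|Y| \le b'$. For group $h$, take the links provided for $X':=\bigcup_{h'>h}X_{h'}$, which has size at most $M_h$. For all three groups the set $Y'$ of Lemma~\ref{lem:stubs} is then $Y$. The stubs of group $h$ avoid $C(Y_h)$, so their vertices are $Y$-shallow. The links of group $h$ lie in $C(Y_{h-1})$.

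Add to $D[C]$ new vertices $s_i^*$ and $t_i^*$ for each $i \in I$. Add an arc from $s_i^*$ to the first vertex in $C$ of each link belonging to $F_i$, and an arc to $t_i^*$ from the last vertex in $C$ of each link belonging to $T_i$. This digraph has the thin bramble $(B_w)_{w \in W(Y)}$, with at least $4k^2+2k$ members. Let $Q$ be a set of fewer than $|I|$ of its vertices. Then $Q$ misses some $s_i^*$. Since $3|Q|<3k$, it also misses one of the links belonging to $F_i$ together with the member $B_w$ indexed by the end $w$ of that link. So $s_i^*$ can reach every member disjoint from $Q$ while avoiding $Q$. The same argument works for the vertices $t_i^*$. By Theorem~\ref{thm:crossbar}, the pairs $(s_i^*,t_i^*)$ have a routing with congestion $2$.

For each $i \in I$ we obtain a walk from $s_i$ to $t_i$ in $D$. It follows the stub of $F_i$, then a link up to $C$, then the path just found, then a link from $C$ to the stub of $T_i$, and finally that stub. We regard the closed paths as the walks of the remaining indices. The instance is infeasible, so some vertex $v$ lies on at least $c+1$ of these $k$ walks. Vertices of $C$ lie on at most two of them, so $v \notin C$.

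Let the \emph{outer part} of a link consist of its vertices outside $C$, except for its end on the stub. The stubs and closed paths come from a partial routing, so $v$ must lie on the outer part of some link. Let $h$ be the first group with such a link. As $v \in C(Y_{h-1})$, it lies on no closed path and on no stub of an earlier group. By (a) it lies on no stub of group $h$, and it lies on only one link of that group. In particular $h \neq 3$.

\emph{Suppose that $h=2$.} Then at least $c$ walks use $v$ on stubs or links of group 3. If $v$ were on the outer part of a link of group 3, there would be at most one such walk, whereas $c \ge 2$. So $v$ lies on $c$ stubs of group 3. If $J=\emptyset$, this proves (i). If $|J|=c$ it is impossible, because then group 3 has at most $k-c \le c-1$ members.

\emph{Suppose that $h=1$.} Then $|J|=c$. At most $c-1$ indices lie outside $J$, so at least two walks with index in $J$ use $v$. Only one of them can do so on a stub or link of group 1. Hence $v$ lies on the stub of a front $F_j$ with $j \in J$, or on one of its links. Starting on that stub, we go to $v$, and then follow the link of group 1 through $v$ to its stub. This walk lies in $C(Y_0)$, and by (c) it avoids $C$. It contains the path required in (ii).
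\end{proof}

\subsection{Closing One Index}\label{sec:close}

The $c$ tails given by Lemma~\ref{lem:complete}(i) can be exchanged at their common vertex. So a path from any of the corresponding fronts to any of these tails can be used to close an index. Such a path cannot be blocked by the other indices, because there are fewer than $c$ of them.

\begin{lemma}\label{lem:close}
For all integers $0 \le m \le k$ and $b \ge 0$ there is an integer $d(m,b) \ge 0$ such that the following holds. Suppose that an instance has a partial routing with $m$ open indices, in which the union of the closed paths has rank at most $b$, and every front and tail has rank at least $d(m,b)$. Then the instance is feasible.
\end{lemma}
\begin{proof}
We use induction on $m$, starting with $d(0,b):=0$. For $m \ge 1$, let $a_1:=a(b)$ and $a_2:=a(a_1)$ be given by Lemma~\ref{lem:complete}, and let $p:=2k(a_2+2)(a_2+1)$. Define
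$$x_0:=a_2, \qquad x_{h+1}:=x_h+1+d(m-1,\,b+a_2+2x_h), \qquad d(m,b):=x_{p+1}.$$
Suppose that the instance is infeasible. Choose $Y_0$ of size at most $b$ such that the closed paths avoid $C(Y_0)$. Lemma~\ref{lem:complete}(i) gives $Y_1 \supseteq Y_0$ with $|Y_1| \le a_1$, a set $J$ of $c$ open indices, and a vertex $u$ that is $Y_1$-shallow on $T_j$ for all $j \in J$. Now apply Lemma~\ref{lem:complete}(ii) with $Y_1$ in place of $Y_0$. We obtain $Y_2 \supseteq Y_1$ with $|Y_2| \le a_2$ and a path $R$ in $D[C(Y_1) \setminus C(Y_2)]$. It leads from a $Y_2$-shallow vertex of a front to a $Y_2$-shallow vertex of a tail, both with index in $J$.

\emph{Trimming.} Let the \emph{depth} of a vertex $v$ on $F_i$ be $\rho(F_i[s_i,v])$, and that of a vertex $v$ on $T_i$ be $\rho(T_i[v,t_i])$. By Observation~\ref{obs:leave}, each front or tail has at most $a_2+2$ maximal subpaths outside $C(Y_2)$. Each of these has rank at most $a_2$, so its vertices have at most $a_2+1$ different depths. Altogether at most $p$ depths occur outside $C(Y_2)$. Choose $h \in \{0,\ldots,p\}$ such that none of them lies in the interval $(x_h,x_{h+1}]$.

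Delete from each front and tail its vertices of depth greater than $x_{h+1}$. The vertex $u$ and the ends of $R$ stay on their paths, as their depths are at most $a_2$. Now all fronts and tails have rank exactly $x_{h+1}$, and all their vertices outside $C(Y_2)$ have depth at most $x_h$.

We will close one index by a path of rank at most $a_2+2x_h$, so that all remaining fronts and tails have rank at least $x_{h+1}-x_h$. By induction the instance is then feasible, a contradiction.

\emph{Closing an index.} If some vertex $v \notin C(Y_2)$ lies on both $F_i$ and $T_i$, then we close $i$ by a path in $F_i[s_i,v] \cup T_i[v,t_i]$, which has rank at most $2x_h$. So assume that this does not happen for any $i$.

Let $R'$ be a shortest subpath of $R$ that leads from a vertex $x \in F_j$ to a vertex $y \in T_{j'}$ for some $j,j' \in J$. An internal vertex of $R'$ lies on no front or tail with index in $J$. It lies on no closed path, since it is in $C(Y_0)$. For every other open index it lies on at most one of the front and the tail. Hence it lies on at most $k-c \le c-1$ paths of the partial routing.

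Since $y \in C(Y_1)$, and $u$ is $Y_1$-shallow on $T_{j'}$, the vertex $y$ precedes $u$ on $T_{j'}$. We close $j$ by a path contained in the walk
$$F_j[s_j,x],\quad R',\quad T_{j'}[y,u],\quad T_j[u,t_j].$$
The first and third parts have rank at most $x_h$ each, and the other two avoid $C(Y_2)$. So the new path has rank at most $a_2+2x_h$.

If $j' \neq j$, we also need a new tail for $j'$. Let $z$ be the first vertex of $T_j$ that lies on $T_{j'}[u,t_{j'}]$; it equals or precedes $u$ on $T_j$. The new tail follows $T_j$ up to $z$, and then $T_{j'}$ up to $t_{j'}$. As $z \notin C(Y_2)$, the path $T_j[z,t_j]$ has rank at most $x_h$. By subadditivity the new tail has rank at least $x_{h+1}-x_h$.

It remains to check the congestion. The new paths share out the old paths $F_j$, $T_j$ and $T_{j'}$. The only vertex that both of them can take from the same old path is $u$, which was on both old tails. So the number of paths through a vertex increases only on the interior of $R'$, and there by at most one. We have obtained a partial routing, as required.
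\end{proof}

\subsection{Proof of Theorem~\ref{thm:struct}}

\begin{lemma}\label{lem:rank}
There is an integer $r$ such that, for every feasible instance and every thin bramble in its digraph, the set of essential vertices has rank at most $r$.
\end{lemma}
\begin{proof}
Let $d(b):=\max_{0 \le m \le k}d(m,b)$. Put $y_0:=0$ and $y_{h+1}:=y_h+2d(ky_h)+2$, and let $r:=ky_{k+1}$. Let $(P_1,\ldots,P_k)$ be a routing, and choose $h \in \{0,\ldots,k\}$ such that no $\rho(P_i)$ lies in $(y_h,y_{h+1}]$.

Keep the paths of rank at most $y_h$ as closed paths. From every other path, keep an initial and a terminal subpath of rank $d(ky_h)+1$. These two are disjoint, since otherwise they would cover a path of rank greater than $y_{h+1}$. We obtain a partial routing whose vertex set has rank at most $r$. It suffices to show that no vertex $v$ outside this set is essential.

The sets $B_w$ that avoid $v$ form a thin bramble in $D-v$, in which the core of a set $Y$ is $C(Y \cup \{v\})$. In passing to this bramble, no rank increases, and none drops by more than one. So Lemma~\ref{lem:close} applies to our partial routing in $D-v$, with $b=ky_h$. Hence $D-v$ contains a routing.
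\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:struct}]
Take $r$ from Lemma~\ref{lem:rank}, take $q$ from Lemma~\ref{lem:bramble} for $N:=2r+1$, and put $\ell:=\max\{q,r\}$. Apply Lemma~\ref{lem:bramble} to $D$ and $Z$. In case (i) we are done. In case (ii), Lemma~\ref{lem:rank} gives a set $Y$ with $|Y| \le r$ such that $C(Y)$ has no essential vertex. As $C(Y)$ contains more than half of $Z$, every other strong component of $D-Y$ contains less than half of $Z$.
\end{proof}

\section{Finding the Least Routing}\label{sec:alg}

We now prove Theorem~\ref{thm:alg}. Let $\ell$ be given by Theorem~\ref{thm:struct}, let $K:=3\ell+3$, and assume $V(D)=[n]$. We join partial solutions along an acyclic ordering of strong components, as Johnson, Robertson, Seymour and Thomas~\cite{jrst} do. In addition, we allow a partial solution to be restricted to a smaller set.

\begin{definition}
A \emph{piece} on a set $A \subseteq [n]$ is a tuple $\cQ=(Q_1,\ldots,Q_k)$, where each $Q_i$ is a union of at most $K$ disjoint paths in $D[A]$, such that every vertex lies in at most $c$ of the $Q_i$. Its \emph{pattern} lists, for each $i$, the set of pairs (first vertex, last vertex) of the paths of $Q_i$. The \emph{restriction} $\cQ[A']$ is obtained by deleting from each $Q_i$ the vertices outside $A'$.
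\end{definition}

The routings are the pieces on $[n]$ with pattern $\pi_0:=(\{(s_i,t_i)\})_{i \in [k]}$. Assign distinct numbers $\varepsilon_{i,e} \in \{2^{-1},2^{-2},\ldots,2^{-kn^2}\}$ to the pairs of an index $i$ and an arc $e$, where we assume that $D$ has no parallel arcs. The \emph{weight} of a piece is
$$\sum_{v \in V(Q_1 \cup \cdots \cup Q_k)}2^v \;+\; \sum_{i=1}^k\ \sum_{e \text{ an arc of } Q_i}\varepsilon_{i,e}.$$
Different pieces with the same pattern have different weights.

\paragraph{The algorithm.}
A \emph{cell} is the set $[n]$, or a strong component of $D[[j] \setminus Z]$ for some $j \le n$ and some $Z$ with $|Z| \le 2\ell+1$. For every cell $A$ and every set $X$ with $|X| \le \ell+1$, fix a list $L(A,X)$. It consists of the strong components of $D[A \setminus X]$ in an acyclic order, followed by the vertices of $A \cap X$ as singletons. Let $\cA$ be the family of all terms of these lists and all unions of their initial segments. It has polynomial size, and it contains all cells and all singletons.

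We keep a table that stores at most one piece for each $A \in \cA$ and each pattern. Initially it stores all pieces on singletons. We then perform $(n+1)^2$ rounds. In each round we form the following candidates from the pieces stored at its start:
\begin{itemize}
\item all restrictions of stored pieces to sets in $\cA$;
\item all tuples obtained from two stored pieces $\cQ'$ and $\cQ''$ by taking, for each $i$, the union $Q'_i \cup Q''_i$ and adding at most $2K$ arcs of $D$.
\end{itemize}
For each $A \in \cA$ and each pattern, we then store the lightest piece on $A$ with that pattern among the candidates and the old entry, if there is one. At the end we return the entry for $([n],\pi_0)$, or report that the instance is infeasible if this entry is empty.

For fixed $k$ and $c$ there are polynomially many entries and candidates, and weights have polynomially many bits. So the algorithm runs in polynomial time. Anything it returns is a routing.

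\begin{proof}[Proof of Theorem~\ref{thm:alg}]
It remains to show that the algorithm succeeds on a feasible instance. Let $\cP=(P_1,\ldots,P_k)$ be the routing of minimum weight, and let $U$ be its vertex set.

Suppose that $\cP[A]$ is a piece. Replacing it by another piece on $A$ with the same pattern turns $\cP$ into another routing, and changes the weight by the difference between the weights of the two pieces. Hence $\cP[A]$ is the unique lightest piece on $A$ with its pattern. We call $A \in \cA$ \emph{solved} once the table stores $\cP[A]$ for $A$. A solved set stays solved, and singletons are solved from the start.

For $0 \le j \le n$ let $G_j:=D[[j] \cup U]$, which contains $\cP$. We claim that
\begin{equation}\label{eq:essential}
\text{every vertex } v>j \text{ of } G_j \text{ is essential in } G_j.
\end{equation}
Indeed, let $\sigma:=\sum_{u \in U,\,u>j}2^u$. A routing in $G_j-v$ would have weight less than $\sigma-2^v+(2^{j+1}-2)+1<\sigma$, whereas $\cP$ has weight at least $\sigma$.

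Call a set $A \subseteq [j]$ \emph{$j$-good} if it is a strong component of $G_j-Z$ for some $Z$ with $|Z| \le 2\ell+1$. Such a set is a cell. By Observation~\ref{obs:leave}, each $P_i$ has at most $2\ell+2$ maximal subpaths in it. We prove by induction on $j$ that all $j$-good sets are solved after $j(n+1)$ rounds. There are no $0$-good sets.

Let $A$ be $j$-good, as witnessed by $Z$. Apply Theorem~\ref{thm:struct} to the instance in $G_{j-1}$ and the set $Z':=(Z \cup \{j\}) \cap V(G_{j-1})$. This gives a set $Y$ of size at most $\ell$. Let $X:=Y \cup \{j\}$.

If $B$ is a term or the union of an initial segment of $L(A,X)$, then $\cP[B]$ is a piece. To see this, note that deleting any subset of $X$ from $A$ leaves at most $3\ell+3=K$ maximal subpaths of $P_i$. Moreover, a path in $D[A \setminus X]$ meets any union of consecutive strong components in at most one subpath.

Let $A'$ be a strong component of $D[A \setminus X]$. Then $A' \subseteq [j-1]$, and $A'$ is a strong component of $G_{j-1}-(Y \cup Z')$. Let $A''$ be the strong component of $G_{j-1}-Y$ that contains it. By the choice of $Y$ one of two cases applies.
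\begin{itemize}
\item \emph{$A''$ contains at most half of $Z'$.} Then $A'$ is a strong component of $G_{j-1}-(Y \cup (Z' \cap A''))$, and the deleted set has size at most $\ell+(\ell+1)$. So $A'$ is $(j-1)$-good.
\item \emph{$A''$ contains no essential vertex of $G_{j-1}$.} Then $A'' \subseteq [j-1]$ by~\eqref{eq:essential}, so $A''$ is $(j-1)$-good. It need not be contained in $A$. Nevertheless $\cP[A']$ is a restriction of $\cP[A'']$, so $A'$ is solved at most one round after $A''$.
\end{itemize}
Thus all terms of $L(A,X)$ are solved after $(j-1)(n+1)+1$ rounds. Let $B$ be the union of an initial segment of the list, and let $B'$ be the next term. Then $\cP[B \cup B']$ arises from $\cP[B]$ and $\cP[B']$ by adding at most $2K$ arcs for each index. So $A$ is solved after at most $n$ further rounds, which completes the induction.

The strong components of $D=G_n$ are $n$-good, so they are solved after $n(n+1)$ rounds. Joining them along $L([n],\emptyset)$ in the same way solves $[n]$ within $n$ more rounds. The algorithm therefore returns $\cP$.
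\end{proof}

\section{Instances in Which Every Vertex Is Essential}\label{sec:sharp}

The following construction forces two families of paths step by step in opposite directions, as in the hardness proof of~\cite{fhw}.

\begin{proof}[Proof of Proposition~\ref{prop:sharp}]
Let $D_n$ consist of two disjoint paths $a_1a_2\ldots a_n$ and $b_nb_{n-1}\ldots b_1$, together with the arcs $(a_i,b_i)$ and $(b_i,a_j)$ for all $i,j \in [n]$. Take $c$ copies of the pair $(a_1,a_n)$ and $c$ copies of the pair $(b_n,b_1)$. Each of the remaining $k-2c$ pairs is of the form $(v,v)$ for its own new isolated vertex $v$. This instance is feasible.

Consider any routing. We show by induction on $i$ that the first $c$ paths begin with $a_1\ldots a_i$ and the next $c$ paths end with $b_i\ldots b_1$. This holds for $i=1$. If it holds for some $i<n$, then no further path can use $a_i$ or $b_i$. The only out-neighbours of $a_i$ are $a_{i+1}$ and $b_i$, and the only in-neighbours of $b_i$ are $b_{i+1}$ and $a_i$. So the statement holds for $i+1$. It follows that every vertex is essential.

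Let $Z$ be the set of all $a_i$ and $b_i$. For any set $Y$, the pairs $\{a_i,b_i\}$ disjoint from $Y$ lie in one strong component of $D_n-Y$. If $|Y|<n/2$, this component contains more than half of $Z$. Since $n$ is arbitrary, no bound $\ell$ exists.
\end{proof}

\section{Conclusion}\label{sec:conc}

We have shown that directed routings with congestion $c$ satisfy a unique linkage theorem precisely when there are fewer than $2c$ pairs, and that in this range they can be found in polynomial time. The degree of our polynomial grows very quickly with $k$, and we have not tried to optimize it. It would be interesting to know whether, for congestion $k-d$ with $k>2d$, it can be made to depend on $d$ alone, as it does for acyclic digraphs~\cite{akmr}.

The first case beyond Theorem~\ref{thm:alg} is $k=2c$. It includes the pair $(k,c)=(4,2)$ singled out in~\cite{bentert}. Proposition~\ref{prop:sharp} shows that our method does not apply to it as it stands. In that construction, however, the large directed tree-width comes from arcs that simple propagation recognizes as useless. We expect this to be typical.

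\begin{conjecture}
For every fixed $c \ge 2$, the problem $(2c,c)$-\textsc{Routing} can be solved in polynomial time.
\end{conjecture}

\begin{thebibliography}{99}

\bibitem{akmr} S.~A. Amiri, S. Kreutzer, D. Marx and R. Rabinovich. Routing with congestion in acyclic digraphs. \emph{Inform. Process. Lett.} 151 (2019), 105836.

\bibitem{classes} J. Bang-Jensen and G. Gutin (eds.). \emph{Classes of Directed Graphs}. Springer, 2018.

\bibitem{bentert} M. Bentert, D. Cavallaro, A. Heindl, K. Kawarabayashi, S. Kreutzer and J. Schr\"oder. The directed disjoint paths problem with congestion. arXiv:2507.12096, 2025.

\bibitem{ccls} V. Campos, J. Costa, R. Lopes and I. Sau. New Menger-like dualities in digraphs and applications to half-integral linkages. \emph{Proc. ESA 2023}. arXiv:2306.16134.

\bibitem{clns} V. Campos, R. Lopes, R. Nogueira and I. Sau. Polynomial directed treewidth forces a large bramble with congestion two. arXiv:2610.13270, 2026.

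\bibitem{emw} K. Edwards, I. Muzi and P. Wollan. Half-integral linkages in highly connected directed graphs. \emph{Proc. ESA 2017}. arXiv:1611.01004.

\bibitem{fhw} S. Fortune, J. Hopcroft and J. Wyllie. The directed subgraph homeomorphism problem. \emph{Theoret. Comput. Sci.} 10 (1980), 111--121.

\bibitem{gkkk} A.~C. Giannopoulou, K. Kawarabayashi, S. Kreutzer and O. Kwon. Directed tangle tree-decompositions and applications. \emph{Proc. SODA 2022}.

\bibitem{jrst} T. Johnson, N. Robertson, P.~D. Seymour and R. Thomas. Directed tree-width. \emph{J. Combin. Theory Ser. B} 82 (2001), 138--154.

\bibitem{kk} K. Kawarabayashi and S. Kreutzer. The directed grid theorem. \emph{Proc. STOC 2015}. The theorem number refers to the journal version, as cited in~\cite{kkkx}.

\bibitem{kkkx} K. Kawarabayashi, S. Kreutzer, O. Kwon and Q. Xie. A half-integral Erd\H{o}s--P\'osa theorem for directed odd cycles. \emph{Proc. SODA 2023}. arXiv:2007.12257.

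\bibitem{perfect} H. Perfect. Applications of Menger's graph theorem. \emph{J. Math. Anal. Appl.} 22 (1968), 96--111.

\bibitem{reed} B. Reed. Introducing directed tree width. \emph{Electron. Notes Discrete Math.} 3 (1999), 222--229.

\bibitem{rs13} N. Robertson and P.~D. Seymour. Graph minors. XIII. The disjoint paths problem. \emph{J. Combin. Theory Ser. B} 63 (1995), 65--110.

\bibitem{rs21} N. Robertson and P.~D. Seymour. Graph minors. XXI. Graphs with unique linkages. \emph{J. Combin. Theory Ser. B} 99 (2009), 583--616.

\bibitem{zhaoxiao} J. Zhao and M. Xiao. Algorithms for minimum-sum disjoint paths in undirected graphs. arXiv:2612.20867, 2026.

\end{thebibliography}

\end{document}
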